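\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tP}{\mathsf P}
\newcommand{\tR}{\mathsf R}
\newcommand{\tO}{\mathsf O}
\newcommand{\tT}{\mathsf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sz}{Sz}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{An Engel-like Sequence Characterizing the Solvable Radical of a Finite Group}
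\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the problem and main result}

By Zorn's theorem, a finite group is nilpotent if and only if it satisfies an Engel identity $[x,y,\dots,y]\equiv1$. Baer's theorem is the stronger, elementwise statement: $y$ lies in the nilpotent radical if and only if for every $x$ some commutator $[x,y,\dots,y]$ is trivial. Bandman, Greuel, Grunewald, Kunyavski\u\i, Pfister and Plotkin \cite{BGGKPP} found a solvable counterpart of Zorn's theorem. We prove the solvable counterpart of Baer's theorem.

Words $w(x,y)$ and $f(x,y,z)$ with $f(x,y,1)=1$ define an {\it Engel-like sequence}
\begin{equation}\label{seq}
u_1(x,y)=w(x,y),\qquad u_{n+1}(x,y)=f(x,y,u_n(x,y)).
\end{equation}
Call $y\in G$ a {\it $u$-Engel element} if for every $x\in G$ there is $n$ with $u_n(x,y)=1$. Let $R(G)$ denote the solvable radical of $G$.

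\begin{theorem}\label{main}
There exist words $w$ and $f$ with $f(x,y,1)=1$ such that, in every finite group $G$, the set of $u$-Engel elements coincides with $R(G)$.
\end{theorem}

The case $R(G)=G$ is a criterion of the kind proved in \cite{BGGKPP}, with a different law $f$: the group $G$ is solvable if and only if $u_n\equiv1$ in $G$ for some $n$.

Theorem \ref{main} proves Conjecture 2.12 of Bandman, Borovoi, Grunewald, Kunyavski\u\i\ and Plotkin \cite{BBGKP}; see also \cite[Problem 2]{Pl} and the open problems in \cite{BGK}. That conjecture asks only for a {\it correct} sequence, one in which $u_n(x,y)=1$ forces $u_{n+1}(x,y)=1$. Here the sequence comes from iterating a single word.

Further Engel-like sequences detecting solvability of the whole group were given by Bray, Wilson and Wilson \cite{BWW} and by Ribnere \cite{Ri}. Guralnick, Kunyavski\u\i, Plotkin and Shalev \cite{GKPS} proved that $y\in R(G)$ if and only if all subgroups $\la x,y\ra$ are solvable. The closest earlier result is due to J.~S.~Wilson \cite{Wi}: there is a profinitely convergent sequence $w_n$ such that $y\in R(G)$ if and only if, for each $x$, almost all $w_n(y,x)$ are trivial. That theorem gives no recursion linking consecutive terms.

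\begin{remark}
Theorem \ref{main} is an existence theorem. Finitely many groups are treated by a general argument, and we do not write $w$ and $f$ out. The proof depends on the classification of finite simple groups.
\end{remark}

We borrow two devices: solving the equation $u_1=u_2$, from \cite{BGGKPP}, and the recursion of \cite{BWW}, which we apply in Suzuki groups. The new difficulty is that $y$ is prescribed. It may be an arbitrary automorphism of an arbitrary simple group, and only $x$ can be chosen.

\subsection{Analogues and problems}

\begin{corol}
If $G\le\GL(d,K)$ for a field $K$, then the $u$-Engel elements of $G$ form its solvable radical.
\end{corol}

\begin{proof}
Elements of $R(G)$ are $u$-Engel by the proof of Proposition \ref{red} below. Conversely, let $y$ be $u$-Engel, and let $G_1\ni y$ be a finitely generated subgroup. Its matrix entries lie in a finitely generated domain. Modulo each maximal ideal, the normal closure of $y$ in $G_1$ is solvable by Theorem \ref{main}, and its derived length is bounded in terms of $d$ by Zassenhaus's theorem. The maximal ideals intersect in zero. So the same bound holds in $G_1$, and hence in $G$.
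\end{proof}

\begin{problem}
Find short words $w$ and $f$ for which Theorem \ref{main} holds.
\end{problem}

\noindent{\it Notation}. Groups act on the right, $a^b=b^{-1}ab$, $[a,b]=a^{-1}a^b$, and commutators are left-normed. We put $x_i=x^{y^i}$, $i\in\Z$. These elements freely generate a subgroup $X$ of the free group on $x,y$. We write $H=\la x_0,x_1\ra\le X$ and $c=[x_0,x_1]$.

If $S$ is a simple group of Lie type over $K=\F_q$ of characteristic $p$, then $\widehat S$ is its group of inner-diagonal automorphisms. An automorphism $y$ of $S$ induces an automorphism $\sigma$ of $K$. Its order is denoted by $r$, and its fixed field by $k_0=\F_{q_0}$. For unitary groups $\sigma$ also acts on $\F_{q^2}$. We freely conjugate $y$ in $\operatorname{Aut}S$. {\it Large} means larger than a suitable absolute constant.

\section{General strategy}

\subsection{Minimal pairs}

Call $(G,y)$ a {\it minimal pair} if $y\notin R(G)$, while $y$ lies in the radical of every proper subgroup containing it and maps into the radical of every proper quotient. Then $R(G)=1$, and $y$ acts nontrivially on some minimal normal subgroup $S^k$, where $S$ is non-abelian simple. Hence $G=S^k\la y\ra$ and $C_G(S^k)=1$. If $k=1$, we have:
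\begin{itemize}
\item[(M)] if $A<S$ is $y$-invariant, then $y$ acts trivially on $A/R(A)$.
\end{itemize}

Let $J$ be the normal closure of $z$ in $X*\la z\ra$.

\begin{theorem}\label{min}
There exist $w\in X'$ and $f\in J'$ such that for every minimal pair $(G,y)$ some $x\in G$ satisfies $u_n(x,y)\ne1$ for all $n$.
\end{theorem}

\begin{prop}\label{red}
Theorem $\ref{min}$ implies Theorem $\ref{main}$.
\end{prop}

\begin{proof}
If $y\in R(G)$, all $x_i$ are congruent modulo $R(G)$. So $u_1\in R(G)$, and $u_{n+1}\in R(G)^{(n)}$ by induction. For the converse, the $u$-Engel property passes to subgroups and quotients. A smallest group with a $u$-Engel element outside its radical therefore gives a minimal pair.
\end{proof}

\subsection{Combining equations}

A {\it sequence} is a homomorphism from $X$ to a group. A {\it type} is a pair $(N,v)$, with $N\lhd X$ and $v\in X$, such that the normal closure $V$ of $v$ in $X$ is perfect modulo $N$. A sequence {\it has this type} if it kills $N$ but not $v$. On such a sequence, $v$ is a nontrivial fixed point of a word in $J'$.

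Suzuki groups need a different notion. Put
$$\omega=(x_0^2x_1^2)^2x_0^2,\qquad \Theta(z)=[(z^{-1})^{x_0^2},z],$$
and let $N_0$ be the normal closure of $x_0^4$, $x_1^4$, $(x_0^2x_1^2)^5$ and $[x_0,x_1^\omega]$. A {\it Suzuki sequence} is one that kills $N_0$ and none of the iterates $\Theta^n(\omega x_0)$.

We shall repeatedly use the following evident fact about normal subgroups $Y,N_1,\dots,N_m$:
\begin{equation}\label{comm}
A\le YN_i\ \text{ for all } i\quad\Longrightarrow\quad \gamma_m(A)\le Y(N_1\cap\dots\cap N_m).
\end{equation}

\begin{lemma}\label{comb}
Let $(N_j,v_j)$, $1\le j\le m$, be types. Suppose that, for each $j\ge 1$, we have $v_j\in N_iN_j$ whenever $0\le i\le m$, $i\ne j$, and that $H$ is solvable modulo $N_0N_j$. Then there are $w\in X'$ and $f\in J'$ such that no $u_n$ vanishes on a sequence of one of these types or on a Suzuki sequence.
\end{lemma}

\begin{proof}
For $0\le j\le m$ put $M_j=\bigcap_{i\ne j}N_i$. Let $j\ge1$. Since $V_j$ is perfect modulo $N_j$, \eqref{comm} gives $V_j\le M_jN_j$. Hence $v_j$ is congruent modulo $N_j$ to some $w_j\in M_j'$, and also to an element of $[[V_j,M_j],V_j]$. Write the latter as $f_j(v_j)$, where $f_j(z)\in J'$ lies in the normal closure of $M_j$.

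By \eqref{comm} again, $H^{(n)}\le N_0M_0'$ for large $n$. So some iterate $\Theta^n(\omega x_0)$ is congruent modulo $N_0$ to an element $w_0\in M_0'$. Put
$$w=w_0w_1\cdots w_m,\qquad g=f_1\cdots f_m,\qquad f(z)=g(z)\,\Theta\bigl(z\,g(z)^{-1}\bigr).$$
On a sequence of the $j$th type, $w=v_j\neq1$ and $g(w)=w$, so $f(w)=w$. On a Suzuki sequence, $w=\Theta^n(\omega x_0)$ and $g\equiv1$, so $f=\Theta$.
\end{proof}

\subsection{Four types}

We shall construct types $\tP$, $\tT$ (Section \ref{sec:psl}) and $\tR$, $\tO$ (Section \ref{sec:rank}). Each has the following properties modulo its normal subgroup $N$.

\begin{itemize}
\item[$\tP$:] $v=c$. The group $H'$ is perfect, and the further relations $x_0^4=x_1^4=1$ make $H$ abelian.
\item[$\tT$:] $v=[x_0^2,x_1^2,x_1^2,x_1^2,x_1^2,x_1^2]$. The group $H$ is solvable, and $H'$ has exponent dividing $12$.
\item[$\tR$:] $v=x_1=[[x_1,x_2],[x_0,x_1]]$, and $H$ is nilpotent of class at most $3$.
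\item[$\tO$:] $v=x_0$ lies in the normal closure of $c$. We have $x_0^2=x_1^2=1$, the group $H$ is a finite $2$-group, and $\la x_0,x_1,x_2\ra$ is solvable.
\end{itemize}
In addition, for $\tT$, $\tR$ and $\tO$ the group $X/VN$ is solvable.

\begin{lemma}\label{sep}
These four types satisfy the hypotheses of Lemma $\ref{comb}$.
\end{lemma}

\begin{proof}
We impose two sets of relations at once. Note that $c=1$ kills the word $v$ of each type.

If $\tP$ is combined with another type, then $H'$ is both perfect and solvable, so $c=1$. The relations of $\tR$, and those of $\tO$, kill the word $v$ of $\tT$. The solvability of $\la x_0,x_1,x_2\ra$ in $\tO$ kills the word $v$ of $\tR$. In these last three cases $X$ becomes solvable, so the word of the other type dies too.

Now impose $N_0$. With $\tP$ we get $c=1$. With $\tR$ or $\tO$, the group $H$ becomes a $2$-group, so $x_0^2=x_1^2=\omega$ and $c=[x_0,x_1^\omega]=1$. With $\tT$, the element $x_0^2x_1^2$ has order dividing $5$ and is inverted by $x_0^2$. Hence it lies in $H'$ and is trivial, and so $v=1$. In all four cases $H$ is solvable.
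\end{proof}

Call a sequence {\it good} if it has one of these four types or is a Suzuki sequence. Sections \ref{sec:psl}--\ref{sec:rest} prove the following.

\begin{theorem}\label{good}
For every minimal pair $(G,y)$ with $k\ge2$ or with $S$ large, there is $x\in G$ such that the sequence $(x^{y^i})$, or a homomorphic image of it, is good.
\end{theorem}

\begin{prop}
Theorem $\ref{good}$ implies Theorem $\ref{min}$.
\end{prop}

\begin{proof}
Let $(G,y)$ be one of the finitely many remaining pairs, so $k=1$. We first find $x$ such that
$$G=\la x,y\ra,\qquad x^4\ne1,\qquad [x,x^y]\ne1.$$
Guest and Levy \cite{GL} proved that if $y\notin R(G)$, then $\la x,y\ra$ is non-solvable for some $x$ of odd prime power order. By minimality, this subgroup is $G$. The $x_i$ generate a group containing $S$, so they do not all commute. If $[x_0,x_1]\ne1$, we are done.

Suppose that $[x_0,x_1]=1$, and consider $x^{\pm1}y$. Neither element commutes with its $y$-conjugate, since this would give $x_0^2=x_1x_{-1}$ and put all $x_i$ in the abelian group $\la x_0,x_1\ra$. If both have trivial fourth power, then $(x_0x_{-1})^2=(x_{-2}x_{-3})^{-2}$. The orders being odd, $x_0x_{-1}x_{-2}x_{-3}=1$. Then $x_0$ commutes with $x_{-2}$, and again all $x_i$ commute. So one of $x^{\pm1}y$ is as required.

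Let $N$ be the kernel of the resulting sequence. The group $X/N$ is almost simple with socle $S$, and its proper quotients are cyclic. We have $N\not\supseteq N_0$. If $N$ contains the normal subgroup of one of the four types, then the sequence has that type. For $\tP$ this is because $c\neq1$, and for the other types because $X/N$ is non-solvable.

Otherwise we add the type $(N,v)$, where $v$ represents a nontrivial element of $S$; equal kernels are used only once. If $N^*$ is $N_0$ or the normal subgroup of any other type, old or new, then $N^*\not\le N$. So $X/NN^*$ is cyclic. The hypotheses of Lemma \ref{comb} are thus preserved, and that lemma gives $w$ and $f$.
\end{proof}

\subsection{Tools}\label{tools}

\subsubsection*{Rational points}
A smooth rational point of a variety lies on an absolutely irreducible component defined over the ground field. By the Lang--Weil estimate \cite{LW}, an absolutely irreducible variety of bounded complexity over a large finite field has rational points outside any proper closed subset of bounded complexity.

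\subsubsection*{Shintani descent}
Let $\widehat S=\mathbf G^F$ and $y\in\widehat S\varphi$, where $\varphi$ is a Steinberg endomorphism with $\varphi^d=F$. By Lang's theorem, there are $h\in\mathbf G^\varphi$ and an isomorphism $\widehat S\cong\mathbf G^{Fh^{-1}}$ that carries $y$ to $\varphi$ and $y^d$ to $h$. Thus $C_{\widehat S}(y)\cong C_{\mathbf G^\varphi}(h)$, and the $\widehat S$-classes in $\widehat Sy$ correspond to the classes of $\mathbf G^\varphi$. We apply this after replacing $y$ by a suitable generator of $\la y\ra$. That changes neither its centralizer nor its invariant subgroups.

\subsubsection*{Outer involutions}
Standard facts on automorphisms and their centralizers are taken from \cite[Chapter 4]{GLS}. Let $S$ be large, of rank at most two. Let $i$ be an involutory field or graph-field automorphism, or a graph involution of $\PSL(3,q)$ or $\PSU(3,q)$. Then:
\begin{itemize}
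\item[(I)] if $(G,y)$ is minimal, then $i\notin\la y\ra$.
\end{itemize}
Indeed, otherwise $y$ centralizes $C_S(i)'$ by (M), which forces $y=i$. But the involutions of $\widehat Si$ are all conjugate. So $y$ is conjugate to $it$ for an involution $t\in C_S(i)'$, contrary to (M).

\subsubsection*{Counting}
Let $B\subseteq Sy$ be a union of double cosets of a subgroup $A\le S$, and put $\delta=|B|/|S|$. Let $\Pr(B)$ be the proportion of $s\in S$ with $y^s\in B$. Orthogonality of characters gives
\begin{equation}\label{frob}
\Pr(B)=\delta+\frac1{|S|}\sum_{\chi\ne1}\overline{\chi(y)}\sum_{g\in B}\chi(g).
\end{equation}
Here $\chi$ runs over the $y$-invariant irreducible characters of $S$, each extended to $G$. Let $m_\chi$ be the dimension of the $A$-fixed space of $\chi$. The operator $\sum_{g\in B}g$ has rank at most $m_\chi$, and $\sum_\chi|\chi(y)|^2=|C_S(y)|$. The Cauchy--Schwarz inequality and Plancherel's formula, used as in Gowers' work on quasirandom groups \cite{Go}, give
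\begin{equation}\label{mix}
\Pr(B)\sim\delta\qquad\text{if}\qquad |C_S(y)|\max_{\chi\ne1}\frac{m_\chi}{\chi(1)}=o(\delta).
\end{equation}
We also have the trivial bound $\Pr(B)\le|C_S(y)|\,\delta$, valid for any subset $B\subseteq Sy$.

\section{$\PSL(2)$ case: details}\label{sec:psl}

\subsection{The type $\tP$}

The following presentation is modelled on the two-bridge knot groups studied by Riley \cite{Ril}. Put
$$W(a,b)=b^{-2}a^{-1}ba^2,\qquad \Pi=\la a,b\mid a^{W(a^4,b^4)}=b^{-1}\ra.$$

\begin{lemma}\label{riley}
The group $\Pi'$ is perfect, and $\Pi/\Pi'$ is cyclic. If $a,b\in\SL(2)$ over a field have equal traces and $\tr[a^8,b^4]=1$, then they satisfy the relation of $\Pi$.
\end{lemma}

\begin{proof}
Let $Y$ be the kernel of the map $a\mapsto1$, $b\mapsto-1$ from the free group to $\Z$. Then $Y/Y'$ is the free $\Z[t^{\pm1}]$-module on $ab$. It is represented faithfully by letting $a$ and $b^{-1}$ act on a line as dilations of ratio $t$, with centres $0$ and $1$. The word $W(a^4,b^4)$ sends $0$ to $1-t^4$. So the relator is a unit multiple of $ab$ in this module, which proves the first assertion.

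For $a,b\in\SL(2)$ with equal traces and $W=W(a,b)$, the Cayley--Hamilton theorem yields
$$\tr(b^{-1}aW)-\tr(a^2W)=(2-\tr ab)(\tr[a^2,b]-1).$$
Suppose that $\tr[a^2,b]=1$. The matrix $\iota=a-b^{-1}$ is then invertible and traceless, and conjugation by it interchanges $a$ and $b$. So $W\iota=\iota^{ab^2}$ is traceless, and the identity says that $\tr(aW\iota)=0$. This means that $W\iota$ inverts $a$.

Apply this to $a^4$ and $b^4$. The matrix $\iota$ changes only by a scalar, and $a$ is a linear combination of $1$ and $a^4$. So $W(a^4,b^4)\iota$ inverts $a$, which is the required relation.
\end{proof}

Let $a,b$ have eigenvalue ratio $\zeta$, with corresponding rank one idempotents $e,e'$, and put $\gamma=\tr ee'$. After scaling $a$ and $b$ into $\SL(2)$, the condition $\tr[a^8,b^4]=1$ reads
\begin{equation}\label{curve}
\gamma(1-\gamma)=D(\zeta)^{-2},\qquad D(\zeta)=(\zeta^4-\zeta^{-4})(\zeta^2-\zeta^{-2}).
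\end{equation}
This curve has the smooth point $\zeta=\gamma=0$, also after substituting $\zeta=\lambda^2$ or $\zeta=\lambda^3$. Hence it has points with $\lambda\ne0$ over every large finite field.

In the course of the proof we shall meet finitely many pairs $(a,b)$ that generate a non-abelian finite simple group and have $a^4\ne1$. We call them {\it listed}. Let $\overline H$ be the subdirect product of $\Pi$ and these groups, with the given generators, and write $\overline H=H/N^*$. It is the direct product of $\Pi$ and some simple groups. Thus $\overline H'$ is perfect, $\overline H/\overline H'$ is cyclic, and $\overline H$ becomes cyclic when $x_0^4=x_1^4=1$ is imposed.

Define $\tP$ by $v=c$, with $N$ the normal closure of $[H,N^*]$ in $X$. A central extension of a cyclic group is abelian, so $\tP$ has the stated properties. A sequence with $c\neq1$ has type $\tP$ as soon as $(x_0,x_1)$, modulo a central subgroup of $\la x_0,x_1\ra$, satisfies the relation of $\Pi$ or is listed. No condition is imposed on the other $x_i$.

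\subsection{The type $\tT$}\label{sec:torus}

Here $S=\PSL(2,q)$ with $p\le3$. For later use we also allow $S=\PSL(3,q)$ or $\PSU(3,q)$ with $p=2$, and call this the {\it $A_2$ case}.

For a Borel subgroup $P$, let $U_P$ be its unipotent radical. Put $\overline U_P=U_P$ for $\PSL(2)$, and $\overline U_P=U_P/Z(U_P)$ in the $A_2$ case. This is a vector space over $K$. For transvections, put $\tau(1+A,1+A')=\tr AA'$.

Write $P_i=P^{y^i}$. If $P_0$ and $P_1$ are opposite, there is a unique $a_1\in U_{P_1}$ carrying $P_2$ to $P_0$. Put $t_1=a_1$ for $\PSL(2)$, and $t_1=a_1^2\in Z(U_{P_1})$ in the $A_2$ case. Call $P$ {\it admissible} if $t_1$ is defined and nontrivial, and then put $\kappa=\tau(t_1,t_1^y)\in K^*$.

Let $\lambda\in K^*$ be a square. Put $\pi=\lambda-1$ if $p=2$ and $\pi=\lambda^2-1$ if $p=3$. We require $\pi\ne0$, and consider the following six equations:
\begin{equation}\label{teq}
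\begin{array}{ll}
\kappa\,\pi^{2(1+\sigma)^2}=1&(\PSL(2),\ p=2),\\
\kappa\,\pi^{4(1+\sigma)^2}=1&(A_2\text{ case}),\\
\kappa\,\pi^{d(1+\sigma)^2}=\epsilon&(\PSL(2),\ p=3,\ d\in\{3,6\},\ \epsilon=\pm1).
\end{array}
\end{equation}
For $p=2$ put $d=2$ and $\epsilon=1$.

Given a solution, let $x$ be the element of the torus of $\la Z(U_{P_0}),Z(U_{P_1})\ra$ which normalizes $P_0$ and $P_1$ and acts on $\overline U_{P_1}$ as $\lambda$. Let $N$ consist of the words vanishing on all sequences $(x^{y^i})$ so obtained. Let $v$ be the word specified for $\tT$.

\begin{lemma}
The pair $(N,v)$ is a type with the properties stated for $\tT$, and all these sequences have this type.
\end{lemma}

\begin{proof}
Write $\lambda_i$ and $\pi_i$ for the $\sigma^i$-conjugates of $\lambda$ and $\pi$. Both $x_0$ and $x_1$ lie in $P_1$, which gives the assertions on $H$. They act on $\overline U_{P_1}$ as $\lambda_0$ and $\lambda_1^{-1}$, and their commutator is $(\lambda_0-1)(\lambda_1-1)a_1$, up to a signed monomial in $\lambda_0,\lambda_1$. So for each $g\in\F_p[\xi_0^{\pm1},\xi_1^{\pm1}]$ there is a word in $H'$, depending only on $g$, whose value in $\overline U_{P_1}$ is
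$$(\lambda_0-1)(\lambda_1-1)\,g(\lambda_0,\lambda_1)\,a_1.$$
The value of $v$ is $(\lambda_0^2-1)(\lambda_1^2-1)^5a_1\ne0$, again up to a signed monomial.

Fix one of the six equations, and let $N^{(j)}$ consist of the words vanishing on the corresponding sequences. It is invariant under the shift $x_i\mapsto x_{i+1}$. For $g\in\pi^{-1}\F_p[\xi^{\pm1}]$, where $\pi=\pi(\xi)$, we have fixed words with values
$$(\pi_0\pi_1)^dg(\lambda_1)\,a_1\in\overline U_{P_1},\qquad -\epsilon(\pi_1\pi_2)^dg(\lambda_1)\,a_1^y\in\overline U_{P_2}.$$
Denote these words, or their squares in the $A_2$ case, by $t^+(g)$ and $t^-(g)$. By \eqref{teq}, in a suitable basis their values are
$$\begin{pmatrix}1&g(\lambda_1)\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-g(\lambda_1)&1\end{pmatrix},$$
with squared entries in the $A_2$ case. Hence, modulo $N^{(j)}$, they generate a quotient $E_1$ of the group $E$ generated by the same matrices over $\Lambda=\F_p[\xi^{\pm1},\pi^{-1}]$.

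The group $E$ contains $n(g)=t^+(g)t^-(g^{-1})t^+(g)$ for $g=1,\xi,\pi$. So it contains the corresponding diagonal matrices, and then all elementary matrices over $\Lambda$. It is perfect, because $\xi^2-1$ is a unit of $\Lambda$. It is the normal closure of $t^+(g)$ for any unit $g$. Indeed, this closure contains $n(g)$, so the quotient is generated by the abelian group $t^+(\Lambda)$.

The normal closure $V$ of $v$ contains $t^+(\pi^m)$ for some $m$, so it contains $E_1$. Consecutive shifts $E_i$ and $E_{i+1}$ of $E_1$ share a normal generator, since $t^-(1)$ is the shift of $t^+(1)^{\pm1}$. So all $E_i$ lie in $V'$ modulo $N^{(j)}$. Now $x_i^2$ is a diagonal element of $E_i$. Therefore $x_0^2,x_1^2\in V'N^{(j)}$ for all six $j$, and \eqref{comm} gives $v\in V'N$.

Finally, $E_i$ contains a word that interchanges $P_i$ and $P_{i+1}$. So each $x_i$ is conjugated into $P_1$ by a fixed word of $V$. As $P_1$ has bounded derived length, $X/VN^{(j)}$ is solvable. By \eqref{comm}, so is $X/VN$.
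\end{proof}

\begin{lemma}\label{tsolve}
Let $r$ be odd, and let $q=3^r$ if $p=3$. If $P$ is admissible and $\kappa\neq\pm1$, then one of the equations \eqref{teq} has a solution. The proportion of $P$ failing this condition is $O(|C_S(y)|/q)$.
\end{lemma}

\begin{proof}
Since $r$ is odd, $1+\sigma$ is bijective on $K^*/\pm1$, a group of odd order. For $p=2$ this gives a solution $\pi\ne0,1$.

For $p=3$, choose $\mu\ne\pm1$ with $\kappa\mu^{6(1+\sigma)^2}=\pm1$. If one of $1\pm\mu$ is a square, take $\pi=\pm\mu$ and $d=6$. Otherwise $1-\mu^2$ is a square; take $\pi=-\mu^2$ and $d=3$. As $-1$ is a non-square, the root $\lambda$ of $\lambda^2=1+\pi$ can be chosen to be a square.

For the last assertion, fix $P$ and vary $y$ in its coset. Outside a set of density $O(1/q)$, the element $y$ is $U_P$-conjugate to $un$, where $u\in U_P$ and $n$ represents the longest element of the Weyl group. Admissibility depends only on $u$, and fails with density $O(1/q)$. As $n$ varies, $\kappa$ takes at least $(q-1)/2$ values, each equally often. Now use the trivial bound of Subsection \ref{tools}.
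\end{proof}

\subsection{Proof of Theorem \ref{good} for $S=\PSL(2,q)$}

\subsubsection*{The case $r\le12$, $y^2\ne1$}
Here $q_0$ is large. Let $e$ be the idempotent with kernel $\xi$ and image $\eta$, where $\xi,\eta\in\mathbb P^1(K)$. Put $x=\lambda e+\lambda^{-1}(1-e)$ with $\lambda\in k_0^*$. Then $x^y$ has the same eigenvalues, and
$$\gamma=\tr ee^y=\frac{(\eta-\xi^y)(\eta^y-\xi)}{(\eta-\xi)(\eta^y-\xi^y)}.$$
By restriction of scalars, \eqref{curve} with $\zeta=\lambda^2$ defines a $k_0$-variety of bounded complexity in $(\xi,\eta,\lambda)$.

Choose $\xi$ with $\xi^{y^2}\ne\xi$. The point $(\xi,\xi^y,0)$ lies on this variety, and the differential of $\gamma$ in $\eta$ is invertible there. So the point is smooth, and $\lambda$ is non-constant on its component. Hence there is a rational point with $\lambda\ne0$. It gives a sequence of type $\tP$.

\subsubsection*{The case $y^2=1$}
By (I), $y\in\PGL(2,q)$. With $x$ as above, $\gamma=-(\tr ey)^2/\det y$, and $\tr ey$ takes every value in $K$. This suffices for $p=2$.

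For odd $p$ we need a point of \eqref{curve}, with $\zeta=\lambda^2$, at which $\gamma$ lies in a prescribed square class. Over a root of $\lambda^8=-1$ the function $D$ has a simple zero, and $\gamma$ has a simple pole. So $\gamma$ is not geometrically a square on the component through the origin. The corresponding double cover is therefore absolutely irreducible and has rational points.

\subsubsection*{The case $r\ge13$}
If $q_0\le3$ and $r$ is odd, then $|C_S(y)|\le24$, and Lemma \ref{tsolve} gives type $\tT$.

Otherwise we choose a pair $(a,b)$ of type $\tP$ in $S$, with $a$ semisimple, $a^2\ne1$, and $b$ conjugate to $a^y$. For large $q_0$, take a point of \eqref{curve} over $k_0$. For bounded $q_0$, work in $\PSL(2,q_1)$, where $q_1=q_0$ if $q_0\ge4$ and $q_1=q_0^2$ otherwise. By Dickson's list of subgroups, this group is generated by two conjugate cyclic subgroups of odd order prime to $p$. We choose generators of these subgroups suitably and list the pair.

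Choose $g\in Sy$ with $a^g=b$, and put $A=C_S(a)$ and $B=AgA$. It suffices to prove that $\Pr(B)>0$, for then $(x,x^y)$ is conjugate to $(a,b)$ for some $x$.

Let $a',a''$ be non-commuting matrices. Prescribing $\tr b'$, $\tr a'b'$ and $\tr a''b'$ confines $b'$ to a line. If $\la a',b'\ra$ is irreducible, this line has at most two points of determinant $1$. Otherwise its direction would be a nilpotent matrix whose kernel is invariant under $a'$ and $b'$.

It follows that $|B\cap sB|=O(q)$ for all $s\in S$ outside $N_S(A)$, while $|B|\asymp q^2$. Let $\mu$ be the uniform measure on $B$, and $\check\mu$ its image under inversion. Then $|S|\,\|\mu*\check\mu\|_2^2=O(1)$. Since $\chi(1)\ge(q-1)/2$, Plancherel's formula shows that $\mu$ has operator norm $O(q^{-1/4})$ in each representation occurring in \eqref{frob}. Its rank there is at most $m_\chi=O(1)$. By Shintani descent, $\sum_\chi|\chi(y)|=O(q_0^3)$. Thus
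$$\Pr(B)=\delta\bigl(1+O(q_0^3q^{-1/4})\bigr)>0.$$

\section{Suzuki case: details}\label{sec:sz}

Let $S=\Sz(q)$, $q\ge8$, and let $\theta$ be the automorphism of $K$ with $\theta^2=2$. We use the matrices $U(a,b)$ and $T$ of \cite[Section 4.1]{BGGKPP}. The $U(a,b)$ form the Sylow $2$-subgroup $U_P$ of a point $P$, which acts regularly on the other points. We have
$$U(a,b)^2=U(0,a^{1+\theta}),\qquad \tr TU(1,b)=b+b^\theta.$$
The involution $t=U(0,1)$ has centralizer $U_P$, and $\la t,T\ra$ is dihedral of order $10$.

Every element of $S$ has odd order or is a $2$-element. The centralizer of a nontrivial element of odd order is cyclic of odd order, and has index $2$ or $4$ in its normalizer. Two involutions with different fixed points have a product of odd order.

The next lemma is the mechanism of \cite{BWW}, in the form we need.

\begin{lemma}\label{bww}
Let $\Omega$ be the set of elements of odd order that neither fix $P$ nor are inverted by $t$. Then $z\mapsto z'=[(z^{-1})^t,z]$ maps $\Omega$ into itself.
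\end{lemma}

\begin{proof}
Put $t_\pm=t^{z^{\pm1}}$, with fixed points $P_\pm\ne P$. Then $z'=t_-^t\,t_+$. The pairs $(t,t_+)$, $(t_-,t)$ and $(t,t_-)$ are conjugate, so $t_+=t_-^u$ for some $u\in U_P$.

If $u=t$, then $z'=1$. In that case $t$ normalizes $C_S(z)$, and hence inverts $z$. So $u\ne t$, and $u$ and $t$ agree at no point other than $P$. Applied to $P_-$, this shows that $t_-^t$ and $t_+$ have different fixed points, so $z'$ has odd order greater than $1$. Applied to $P^{t_-}$, it shows that $z'$ does not fix $P$.

Suppose that $t$ inverts $z'$. As $t_+$ also inverts $z'$, the cyclic group $A=C_S(z')$ contains $tt_+$. It therefore contains $t_-t=(tt_+)^{z^{-1}}$ as well. So $z$ normalizes $A$, and being of odd order it lies in $A$. Then $t$ inverts $z$, a contradiction.
\end{proof}

Let $x_0=U(1,b)$ with $b\notin\F_2$, and let $x_1$ be any element with $x_1^2=t^T$. Then $x_0^2=t$ and $\omega=T$. Also $x_1^\omega=U(1,b')$ commutes with $x_0$. The elements $\omega x_0$ and $\omega x_0t$ have non-zero trace, so $\omega x_0\in\Omega$. By Lemma \ref{bww}, every sequence with these $x_0,x_1$ is a Suzuki sequence.

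Now let $y\ne1$ be any automorphism, and let $P$ be a point moved by $y$. Take an involution $t_0\in U_P$. The pair $(t_0,t_0^y)$ is conjugate to some $(U(0,\alpha),U(0,\beta)^T)$, and its class is determined by $\alpha\beta$. Scaling $t_0$ by $\mu$ multiplies $\alpha\beta$ by $\mu^{1+\sigma}$. As $r$ is odd, we can achieve $\alpha\beta=1$. We may thus assume that $t^y=t^T$, and take $x=U(1,b)$ with $b\notin\F_2$.

The same scaling settles the Ree groups ${}^2G_2(q)$. There we can achieve $\alpha\beta=\pm1$ for an element $x\in Z(U_P)$. So $x$ and $x^y$ generate distinct subgroups of order $3$ in ${}^2G_2(3)'\cong\PSL(2,8)$. They generate this group, and we list the pair.

\section{Groups of higher rank: details}\label{sec:rank}

In this section $(G,y)$ is minimal, and $S$ is large, of Lie type and of rank at least two. A {\it duality} is an automorphism of a rank two group that interchanges the two types of panels.

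\subsection{Reduction}

\begin{lemma}\label{aniso}
One of the following holds:
\begin{enumerate}
\item $y$ has odd order, preserves the types of the building, and normalizes no proper parabolic subgroup;
\item $y$ is a duality of $\PSL(3,q)$ or of $\Sp(4,2^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $y$ fixes all chambers of any proper residue it stabilizes. By (M), it acts trivially on the factors that belong to non-solvable Levi components. This proves the claim for $q\ge4$.

If $q\le3$, the rank is large. We may then shrink the residue to its solvable factors, whose types are pairwise non-adjacent nodes. If $y$ acts nontrivially on one of them, adjoin the $y$-orbit of a neighbouring node. The new residue is still proper, and $y$ acts nontrivially on its non-solvable part. This contradicts (M), and the claim follows.

Suppose that $y$ stabilizes a proper residue, and hence fixes a chamber. If $y$ preserved types, it would fix all adjacent chambers, and so all chambers. Thus $y$ has a nontrivial orbit on the types. The corresponding residue is stabilized and acted on nontrivially, so it is the whole building. Hence $y$ is a duality.

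Next let $g\in\la y\ra$ have order $2$, or order $3$ if $S$ is of type $D_4$. Either $O_p(C_S(g))\ne1$, or the layer of $C_S(g)$ is a nontrivial product of groups of Lie type in characteristic $p$. In the latter case $y$ centralizes the layer, by (M). In both cases $y$ normalizes a nontrivial $p$-subgroup, and hence a proper parabolic subgroup, by the Borel--Tits theorem. So (1) holds unless $y$ is a duality.

It remains to exclude a duality of $G_2(3^m)$. By (I), the involution of $\la y\ra$ is inner. Then $y$ interchanges the two components of its centralizer, contrary to (M).
\end{proof}

For the rest of this section, assume (1) and $S\ne\PSL(3,q)$. Let $UT$ be the standard Borel subgroup, and let $\mathcal N$ be the stabilizer in $G$ of the standard apartment. Call $n\in\mathcal N$ {\it full} if its image in the Weyl group lies in no proper standard parabolic subgroup. The following lemma is related to Steinberg's cross-section of the regular classes \cite{St}.

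\begin{lemma}\label{section}
For every full $n\in\mathcal N\cap Sy$, the element $y$ is $S$-conjugate to an element of $Un$.
\end{lemma}

\begin{proof}
Let $\nu(n)$ be the number of cosets $gU\subset S$ with $y^g\in UnU$. Let $A_n$ be the Hecke operator of $UnU$ on $\F_p[G/U]$. It commutes with the left action of $G$. The operator $y^{-1}A_n$ preserves $\F_p[S/U]$, and its trace there is $\nu(n)$ modulo $p$.

The relations in characteristic $p$ are as follows \cite[Chapter 6]{CE}. We have $A_nA_{n'}=A_{nn'}$ if the lengths add. For a simple reflection $s$, we have $A_{n_s}^2=-A_{n_s}\mathbf e_s$. Here $\mathbf e_s$ is the average over the intersection $T_s$ of $T$ with the rank one subgroup of $s$.

The groups $T_s$ generate $T$, and $s$ acts trivially on $T/T_s$. Let $n$ be full and let $j$ be a large power of $p$. Then
$$A_n^j=(-1)^{j\ell(n)-\ell(n_0)}A_{n_0}\mathbf e,$$
where $\mathbf e$ is the average over $T$, and $n_0\in\mathcal N\cap Sy^j$ represents the longest element. The product $A_{n_0}\mathbf e$ does not depend on $n$.

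A matrix over $\F_p$ has the same trace as its $j$th power. So $\nu(n)\equiv(-1)^{\ell(n)}\nu_0\pmod p$ for all full $n$, with $\nu_0$ independent of $n$. If $n$ is not full, then $\nu(n)=0$ by (1). Since $\sum_n\nu(n)=|S:U|$ is prime to $p$, we get $\nu_0\not\equiv0$. Finally, every element of $UnU$ is conjugate to an element of $Un$.
\end{proof}

Since $y$ has odd order, we may assume that $Sy$ contains the product of a field automorphism and a diagonal automorphism of odd order modulo $S$. The diagonal factor is needed only for types $A$ and $E_6$, twisted or not.

\subsection{The type $\tR$}

Let $N$ be the normal closure of all shifts of $\gamma_4(H)$ and of the relation
\begin{equation}\label{relR}
x_1=[c_1,c_0],\qquad\text{where } c_i=[x_i,x_{i+1}].
\end{equation}
Put $v=x_1$. Modulo $N$, the normal closure of $x_i$ contains $x_{i\pm1}$, and $x_i$ lies in its derived subgroup. So $V=V'=X$ modulo $N$, and $\tR$ has the stated properties.

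\subsubsection*{Groups other than symplectic, unitary and ${}^2F_4$}
Let $\theta$ be the highest root, and let $\alpha$ be a long simple root such that $\theta-\alpha$ is a root. They give a subgroup $\SL(3,K)$, possibly modulo its centre. Write its elementary matrices as $e_{ij}$, so that $e_{12}(K)=U_\theta$ and $e_{13}(K)=U_{\theta-\alpha}$. The group $U$ centralizes $U_\theta$, and it centralizes $U_{\theta-\alpha}$ modulo $U_\theta$.

There is $n'\in Sy$ that normalizes $U$ and $T$ and centralizes all $e_{ij}(1)$. Indeed, a field automorphism has these properties. Where a diagonal factor occurs, $\alpha$ has a long neighbour orthogonal to $\theta$. Then $T$ induces all diagonal automorphisms of our $\SL(3,K)$, and we correct $n'$ by an element of $T$.

Let $n$ be the product of $n'$ and the permutation matrix that sends $e_{ij}$ to $e_{i+1,j+1}$, with indices modulo $3$. It makes $\theta$ negative, so it is full. By Lemma \ref{section}, we may assume that $y=un$ with $u\in U$. For $x=e_{12}(1)$ we get
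$$x_1=e_{23}(1),\qquad c_0=e_{13}(1),\qquad c_1=c_0^{un}\in e_{21}(1)\,e_{23}(K).$$
Thus $[c_1,c_0]=e_{23}(1)$, and $\la x_0,x_1\ra$ has class $2$. The sequence has type $\tR$.

\subsubsection*{Symplectic and unitary groups}
Use an alternating or skew-Hermitian form, with hyperbolic pairs $(e_1,f_1),(e_2,f_2)$ at the start of the standard basis. Let $n$ be a $\sigma$-semilinear isometry with
$$e_1\mapsto e_2\mapsto f_1\mapsto f_2\mapsto-e_1,$$
diagonal on the rest of the basis. In the unitary case of dimension at least five, we adjust the determinant on the remaining vectors so that $n\in Sy$.

The element $n$ is full, so we may assume that $y=un$. The vectors $v_i=e_1y^i$ then satisfy
$$\la v_i,v_i\ra=\la v_i,v_{i+1}\ra=0,\qquad \la v_i,v_{i+2}\ra=1.$$
Write $a^2$ for the operator $\xi\mapsto\la\xi,a\ra a$, and $a\cdot b$ for $\xi\mapsto\la\xi,a\ra b+\la\xi,b\ra a$. Thus $a\cdot a=2a^2$. Conjugation by an isometry acts on these expressions by substitution.

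Take $x=1+v_0\cdot v_1-v_0^2$, an element of $S$. The element $x_1$ fixes $v_1$ and sends $v_0$ to $v_0+v_1$. Hence
$$c_0=1+v_1^2-v_0\cdot v_1,\qquad c_1=1+v_2^2-v_1\cdot v_2.$$
Next, $c_0$ fixes $v_1$ and sends $v_2$ to $v_2+v_1$. Hence $[c_1,c_0]=1+v_1\cdot v_2-v_1^2=x_1$.

Also, $x_1$ acts unipotently on the abelian group $1+\F_pv_0^2+\F_p\,v_0\cdot v_1+\F_pv_1^2$, which contains $x_0$. So $\la x_0,x_1\ra$ has class at most $3$, and the sequence has type $\tR$.

\subsection{The type $\tO$}

Let $S={}^2F_4(q)$. Number its sixteen root groups $U_i$ cyclically, so that $U=U_1\cdots U_8$ and the even indices belong to Suzuki groups. For even $i$, the group $Y_i=Z(U_i)$ is the centre of the unipotent radical of a maximal parabolic subgroup. It centralizes $U_j$ for $|i-j|\le4$.

Let $n\in Sy$ be the product of a field automorphism and an element of ${}^2F_4(2)$, chosen so that $U_i^n=U_{i+2}$. It is full, so we may assume that $y=un$. Conjugating successively by elements of $U_3,\dots,U_8$ removes the components of $u$ in $U_1,\dots,U_6$. So we may assume that $u\in U_7U_8$.

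Then $u$ centralizes $Y_4,Y_6,Y_8,Y_{10}$. Let $\xi_{-2}$ be the involution of $Y_4$ defined over $\F_2$, and put $\xi_{i+1}=\xi_i^y$. It follows that $\xi_{-2},\dots,\xi_2$ are the involutions of $Y_4,Y_6,\dots,Y_{12}$ in ${}^2F_4(2)$.

Take $x=\xi_{-1}\xi_1$, so that $x_i=\xi_{i-1}\xi_{i+1}$ is an involution. The element $\xi_0$ commutes with all five involutions. The group $\Delta=\la\xi_{-2},\xi_2\ra$ is dihedral of order $10$, and so is $\la x_{-1},x_1\ra$. Put $\rho=x_{-1}x_1=\xi_{-2}\xi_2$.

The Suzuki group $\la U_4,U_{12}\ra$ acts doubly transitively on the conjugates of $Y_6$, among which is $Y_{10}$. So these conjugates commute, and the $\Delta$-conjugates of $\xi_{-1}$ generate an elementary abelian group. The reflection $s\in\Delta$ interchanging $\xi_{\pm2}$ also interchanges $\xi_{\pm1}$. Since $\xi_{-2}$ centralizes $\xi_{-1}$, we get $x_0=\xi_{-1}\xi_{-1}^{\rho^j}$ for some $j$. Therefore the five conjugates of $x_0$ under $\la\rho\ra$ commute and have trivial product, that is,
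\begin{equation}\label{relO}
x_0=\prod_{j=1}^4[x_0,\rho^j],\qquad \rho=x_{-1}x_1.
\end{equation}

Let $N$ be the normal closure of all shifts of the relations satisfied by $x_{-1},x_0,x_1$ in this fixed finite group. Put $v=x_0$, and work modulo $N$.

The elements $x_i$ and $x_{i+2}$ are conjugate, so $x_{\pm2}\in V$. The shifts of \eqref{relO} give $x_{\pm1}\in V$, and then \eqref{relO} gives $x_0\in V'$. Thus $V=V'=X$.

The group $\la x_{-1},x_0,x_1\ra$ is solvable, and $\la x_0,x_1\ra$ is a $2$-group. Finally, $x_0$ commutes with $s\xi_0$, which together with $x_1$ generates $\la x_{-1},x_1\ra$. So $c=1$ implies $[x_0,\rho]=1$, and hence $x_0=1$. This gives all the properties stated for $\tO$.

\section{The remaining groups}\label{sec:rest}

\subsection{The groups $\PSL(3,q)$ and $\PSU(3,q)$}

Say that $y$ is of {\it graph kind} if it is a duality of $\PSL(3,q)$, or if $S=\PSU(3,q)$ and $\sigma$ has even order on $\F_{q^2}$. A {\it Levi $\SL(2)$} is the subgroup $\SL(2,q)$ fixing a non-incident point-line pair or, in the unitary case, a non-isotropic point. An element of $\widehat S$ is {\it regular} if it is represented by a cyclic matrix.

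\begin{lemma}\label{a2}
Let $(G,y)$ be minimal and $S$ large.
\begin{enumerate}
\item The element $y$ normalizes no Levi $\SL(2)$.
\item If $h=y^r$ lies in $\widehat S$, then $h$ is regular.
\item If $y$ is of graph kind, then $p=2$, and either $y$ is a $2$-element or $S=\PSU(3,2^r)$ with $r$ odd.
\item If $r>1$, then $|C_S(y)|=O(q_0^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $y$ centralizes this subgroup, by (M). So $y$ is a homology, a graph involution, or (for odd $p$) a graph automorphism of order $4$. A homology acts nontrivially on another Levi $\SL(2)$. A graph involution is excluded by (I). In the last case, $y$ is conjugate to $it$, where $i$ is a graph involution and $t\in C_S(i)\cong\mathrm{SO}(3,q)$ has order $4$. This contradicts (M).

(2) A non-regular element is trivial, a homology or a transvection. In the Shintani model it lies in a $\varphi$-stable Levi subgroup of type $A_1$, contrary to (1).

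(3) The involution $i\in\la y\ra$ is inner by (I). By (1), we have $p=2$, and $i$ is a transvection. An element $g\in\la y\ra$ of odd prime order commutes with $i$. So it is a homology, which (1) excludes, or a field automorphism. As $i$ acts nontrivially on $C_S(g)$, this group must be solvable. Hence it is $\PSU(3,2)$.

(4) If $y^r\in\widehat S$, use (2) and Shintani descent. In the last case of (3), the centralizer is bounded. Otherwise $y^r$ is a $2$-element given by a bilinear form $\beta$, and $y^{2r}\ne1$ by (I). The alternating form $\beta+\beta^{\mathsf t}$ has rank $2$, so $y^{2r}$ is regular unipotent. Its centralizer in $S$ has two layers isomorphic to $K$. The element $y$ acts semilinearly on them, with at most $q_0$ fixed points on each.
\end{proof}

\subsubsection*{Collineations of $\PSL(3,q)$, and $\PSU(3,q)$ for odd $q$}
Here $y$ is not of graph kind. We take a homology $x=1+(\zeta-1)e$, where $e$ is a rank one idempotent, orthogonal in the unitary case. It lies in $S$ if $\zeta$ is a cube in $K^*$, respectively in the group of elements of norm one.

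If $\gamma=\tr ee^y\ne0,1$, then $\la x,x^y\ra$ acts faithfully and irreducibly on a plane. The eigenvalue ratios there are $\zeta$ and $\zeta^\sigma$. We claim that every $\gamma\in K\setminus\{0,1\}$ occurs.

In the linear case, write $e:\xi\mapsto\phi(\xi)v$ with $\phi(v)=1$. Then $\gamma=\phi(vy)\phi(vy^{-1})^\sigma$. The vectors $v,vy,vy^{-1}$ are independent by Lemma \ref{aniso}, and the claim follows.

In the unitary case, $\gamma$ is the norm of $\la v,vy\ra$ for a unit vector $v$. If $r\ge3$, apply \eqref{mix} with $A$ the stabilizer of $\la v\ra$. We have $\delta\asymp1/q$ and $\chi(1)\ge q^2-q$. Also $m_\chi\le3$, because all orbitals of $\widehat S$ on the non-isotropic points are self-paired. Since $|C_S(y)|=O(q^{2/3})$, the claim follows.

If $r=1$, then $y$ is a cyclic matrix, with characteristic polynomial $\Phi=\xi^3-d_2\xi^2+d_1\xi-d_0$. For each $g$ of norm $\gamma$, the space $\F_{q^2}[\xi]/\Phi$ carries a unique $\xi$-invariant Hermitian form with $\la1,1\ra=1$ and $\la\xi,1\ra=g$. It has $\la\xi^2,1\ra=d_2g-d_1+d_0\gamma/g$. So its Gram determinant is a Laurent polynomial in $g$ with leading term $\bar d_0g^3$, and we can choose $g$ so that the form is non-degenerate. Similar unitary matrices are conjugate in the unitary group \cite{Wa}. This proves the claim.

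We now choose $\zeta$ and $\gamma$. For large $q_0$, take a point of \eqref{curve} with $\gamma\in k_0$ and $\zeta=\lambda^3$. In the linear case we take $\lambda\in k_0^*$, and such points exist.

In the unitary case we need $\lambda^{q_0+1}=1$, so we consider a double cover of this conic. We have $D=s^3-4s$ with $s=\lambda^6+\lambda^{-6}$. The cubic $D-2$ has a root $s\ne\pm2$ of odd multiplicity. So the discriminant $1-4/D^2$ is not a square in $\overline k_0(\lambda)$, and the cover is absolutely irreducible. In both cases $\zeta^\sigma=\zeta$, and we obtain type $\tP$.

Finally, let $q_0$ be bounded, so that $h=y^r$ has bounded order. Every prime divisor of $r$ divides this order. Otherwise $\la y\ra$ contains a field automorphism $g$ of prime order. Then $y$ centralizes $C_S(g)'$ by (M), so $\la y\ra=\la g\ra$ and $h=1$, contrary to Lemma \ref{a2}(2).

As $r$ is large, it thus has a bounded divisor $j\ge7$. Let $\zeta$ have order a Zsigmondy prime divisor of $q_0^j-1$, respectively of $q_0^{2j}-1$. This order is at least $7$. Take any $\gamma\in\F_{q_0^j}\setminus\{0,1\}$. By Dickson's theorem, $x$ and $x^y$ generate a simple group $\PSL(2,q')$ of bounded order modulo scalars on the plane. We list the pair.

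\subsubsection*{Dualities of $\PSL(3,2^m)$, and $\PSU(3,2^m)$}
We solve \eqref{teq}. First we note that all but $O(q^2)$ of the Borel subgroups opposite to their images are admissible.

In the unitary case, a non-admissible one would give a $y$-invariant line through $P_0,P_1,P_2$, contrary to Lemma \ref{a2}(1). In the linear case, a flag $(\xi,l)$ is non-admissible only if $\xi,\xi^{y^2},l^y$ are collinear, or the dual condition holds. If $\xi^{y^2}\ne\xi$, the first condition determines $l$. Moreover, $y^2\ne1$ fixes only $O(q)$ points. This gives the bound.

If $r\ge3$ is odd, Lemmas \ref{tsolve} and \ref{a2}(4) apply.

Let $r=1$. Then $\kappa$ is a rational function of bounded degree on the flag variety, and it is not identically zero. For the transvection $t$ defined by a vector $v$ and a linear form $\phi$, the function $\kappa$ differs from $\tau(t,t^y)$ by a square.

If $y$ is inner-diagonal, then $\tau(t,t^y)=\phi(vy)\phi(vy^{-1})$. This is not a square, because $y$ is cyclic. Otherwise $\tau(t,t^y)=\beta(v,v)\beta^*(\phi,\phi)$, where $\beta$ is the bilinear form defining $y$ and $\beta^*$ is its dual. This is not a square, because $\beta$ is not symmetric. So $\kappa$ is non-constant. Some rational flag has $\kappa\ne0,1$, and Lemma \ref{tsolve} applies.

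Let $r$ be even. By Lemma \ref{a2}(3), it is a power of $2$. The kernel of $1+\sigma$ on $K^*$ has order $q_0+1$, which is prime to the order of its image $I$. So $1+\sigma$ is bijective on $I$.

Fix $P$ and $1\ne t\in Z(U_P)$. Let $B$ consist of the $g\in Sy$ with $\tau(t,t^g)\in I$. Apply \eqref{mix} with $A=U_P$. Here $\delta\asymp1/q_0$, $m_\chi\le6$, $\chi(1)\ge q^2-q$ and $|C_S(y)|=O(q_0^2)$. So a proportion $\asymp1/q_0$ of all Borel subgroups have $\tau(t,t^y)\in I$, and one of them is admissible. Scaling $t$ multiplies $\tau(t,t^y)$ by an element of $I$, so $\kappa\in I$. Hence \eqref{teq} has $q_0+1$ solutions $\pi$, and we take one with $\pi\ne1$.

\subsection{Dualities of $\Sp(4,2^m)$}

Let $\psi$ be the special isogeny, whose square is the $2$-Frobenius. We apply Shintani descent with $\varphi=\psi^j$, where $j$ is an odd divisor of $m$, and with $d=2m/j$. This gives $h\in\Sz(2^j)$.

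By (I), $h$ has even order. So it is a $2$-element, and we may assume that $h\in\Sz(2)=\mathbf G^\psi$. Choose $h_1\in\la h\ra$ with $h_1^j=h$. The fixed group of $\psi^dh_1^{-1}$ is a $y$-invariant subgroup $\Sp(4,2^{m/j})$, on which $y$ acts as a duality. By (M), we have $j=1$. Hence $|C_S(y)|\le20$.

The subgroup $A_6<\Sp(4,2)$ is generated by $a=(1\,2\,3)$ and $b=(1\,2\,4)(3\,5\,6)$. We list this pair. The two classes of elements of order $3$ in $S$ are interchanged by $y$, so $b=a^g$ for some $g\in Sy$.

Put $A=C_S(a)\cong C_{q\pm1}\times\SL(2,q)$ and $B=AgA$. Since $C_S(A_6)=1$, we have $\delta\asymp q^{-2}$. By the character table \cite{En}, a nontrivial $\chi$ has degree between $q(q-1)^2/2$ and $O(q^4)$. Its values are $O(q^2)$ on the involutions of $A$, $O(q)$ on the other non-regular elements of $A\setminus\{1\}$, and $O(1)$ on the regular ones. These three sets have densities $O(q^{-2})$, $O(q^{-1})$ and $O(1)$ in $A$, so $m_\chi=O(1)$. By \eqref{mix}, some pair $(x,x^y)$ is conjugate to $(a,b)$.

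\subsection{Alternating groups}

Let $S=A_n$ with $n>8$. If all cycles of $y$ have length at most $4$, then $y$ acts nontrivially on an invariant set of $5$ to $8$ points, contrary to (M). So $y$ has a cycle $(0\,1\,2\,3\,4\dots)$. For $x=(0\,1\,3)$ we have $x^y=(1\,2\,4)$. These two elements generate $A_5$, and we list the pair.

\subsection{The case $k\ge2$}

Here $y$ permutes the factors of $S^k$ cyclically. So we can choose $x\in S^k$ such that $x_0$ and $x_1$ have any prescribed first coordinates. Projection to that coordinate gives a sequence in $S$.

By Barry and Ward \cite{BaW}, every non-abelian finite simple group has a minimal simple subgroup. By Thompson \cite{Th}, this subgroup is $\Sz(q)$, $\PSL(2,q)$ or $\PSL(3,3)$. In $\Sz(q)$, Section \ref{sec:sz} supplies a pair $(x_0,x_1)$ that gives a Suzuki sequence. In $\PSL(2,q)$ with $q$ large, a point of \eqref{curve} gives type $\tP$. For each of the finitely many other groups, we list a generating pair whose first element has odd order. None of these conditions involves the other $x_i$, so the projected sequence is good.

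Every large simple group has now been considered, and only finitely many pairs have been listed. This proves Theorem \ref{good}, and with it Theorems \ref{min} and \ref{main}. \qed

\end{document}
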